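\documentclass[12pt,reqno,oneside]{amsart}

\usepackage{amsthm,amssymb,tikz,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\qb}[2]{\binom{#1}{#2}_{\!\alpha}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[A double shot of $\beta$]{A double shot of $\beta$: the dynamical localization transition for the almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

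\begin{document}

\begin{abstract}
We show that, for every irrational frequency, phase-averaged dynamical localization for the almost Mathieu operator sets in at $\log\lambda=2\beta(\alpha)$, twice the spectral threshold. We compute the exact decay rate above this line and the critical moment between the two lines.
\end{abstract}

\maketitle

\section{Introduction}

Aubry and Andr\'e \cite{AA} predicted that the almost Mathieu operator (AMO)
\begin{equation}\label{eq:AMO}
(H_\theta u)_n=u_{n+1}+u_{n-1}+2\lambda\cos2\pi(\theta+n\alpha)\,u_n,
\end{equation}
with irrational frequency $\alpha$ and phase $\theta\in\bbT=\bbR/\bbZ$, describes an insulator when $\lambda>1$. The prediction has two readings. The spectral one, Anderson localization, asks for a basis of exponentially decaying eigenfunctions. The dynamical one asks that a wave packet stay in place for all times, with bounds that can be averaged over $\theta$. The first does not imply the second \cite{dRJLS}.

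The spectral question is by now well understood. Let $L=\log\lambda$, and let $\beta=\beta(\alpha)$ be the exponential rate at which $\alpha$ is approximated by rationals. Jitomirskaya \cite{J99} proved localization for Diophantine $\alpha$ and almost every $\theta$. For general $\alpha$ and almost every $\theta$, the transition from singular continuous to pure point spectrum lies at $L=\beta$, by Avila--You--Zhou \cite{AYZ} and Jitomirskaya--Liu \cite{JL18}. For the countably many phases with $2\theta\in\alpha\bbZ+\bbZ$, Liu \cite{Liu25,Liu26} located it at $L=2\beta$. Two recent preprints \cite{JL26,Cum} give the threshold for every pair $(\alpha,\theta)$.

Less is known about the dynamical question. Germinet--Jitomirskaya \cite{GJ01} bounded the averaged moments of the position operator, and Jitomirskaya--Kr\"uger \cite{JK13} proved that the averaged transition amplitudes decay exponentially. Jitomirskaya--Kr\"uger--Liu \cite{JKL} and Ge--You--Zhou \cite{GYZ} showed that the rate is exactly $L$. These results concern Diophantine frequencies. For $\beta>0$, to our knowledge, neither the threshold nor the rate has been determined. The spectral type at individual phases does not decide the matter, because an average over $\theta$ requires estimates that are uniform in $\theta$.

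Our approach grows out of the argument by which Cedzich and Li \cite{CL}, following Puig \cite{Puig}, open the spectral gaps of the unitary AMO. There, conservation of the Wronskian on one side of Aubry--Andr\'e duality excludes a degeneracy on the other side. We write down the conservation law for the Wronskians of a solution with all of its translates and mirror images at once. The result is a single self-dual equation, free of the energy, which can be iterated in closed form. Iteration on one side of the duality bounds the transition amplitudes from above. On the other side it expresses a tunnelling amplitude at any distance through one conserved Wronskian, and a version of Puig's argument keeps that Wronskian away from zero.

In this way we settle the dynamical question for every irrational frequency. The exponential rate is $\max\{L-2\beta,0\}$. For $\beta<L<2\beta$ almost every operator is localized, and yet the averaged $p$-th moment is infinite as soon as $p>L/(2\beta-L)$. This exponent is sharp.

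\section{The model and results}

Throughout, $\alpha$ is irrational with continued fraction approximants $p_k/q_k$, $\|x\|$ is the distance from $x\in\bbR$ to $\bbZ$, and
\[
\lambda>1,\qquad L=\log\lambda,\qquad \beta=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}\in[0,\infty].
\]
We measure transport between two sites by
\[
A_\theta(n,n')=\sup_{t\in\bbR}|\langle\delta_n,e^{-itH_\theta}\delta_{n'}\rangle|,\qquad
Q_\theta(n,n')=\sup_{g\in C(\bbR),\,|g|\le1}|\langle\delta_n,g(H_\theta)\delta_{n'}\rangle|.
\]
Thus $A_\theta\le Q_\theta\le1$. If the spectrum is pure point, $Q_\theta(n,n')$ is the eigenfunction correlator $\sum_u|u_nu_{n'}|$. For $X\in\{A,Q\}$ put
\[
\gamma_-(X)=\liminf_{N\to\infty}\frac{-1}{N}\log\int_\bbT X_\theta(0,N)\,d\theta,
\]
and define $\gamma_+(X)$ in the same way with $\limsup$. One speaks of \emph{exponential dynamical localization in expectation} if $\gamma_->0$. With $\psi_t=e^{-itH_\theta}\delta_0$, the averaged tails and moments are
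\[
\calT(R)=\int_\bbT\sup_t\sum_{|n|\ge R}|\psi_t(n)|^2\,d\theta,\qquad
\calM_p=\int_\bbT\sup_t\sum_{n}|n|^p|\psi_t(n)|^2\,d\theta .
\]
Our main results are the following two theorems.

\begin{theorem}\label{thm:rate}
For every irrational $\alpha$, every $\lambda>1$ and $X\in\{A,Q\}$,
\[
\gamma_-(X)=\max\{L-2\beta,\,0\}.
\]
If $L>\beta$, then moreover $\gamma_+(X)=L$.
\end{theorem}

\begin{theorem}\label{thm:moments}
Let $L>\beta$. Put $p_*=L/(2\beta-L)$ if $L<2\beta$, and $p_*=\infty$ otherwise. Then
\[
\liminf_{R\to\infty}\frac{-\log\calT(R)}{\log R}=p_*.
\]
Hence $\calM_p<\infty$ for $0<p<p_*$ and $\calM_p=\infty$ for $p>p_*$. By contrast, for almost every $\theta$ one has $\sup_t\sum_n|n|^p|\psi_t(n)|^2<\infty$ for all $p>0$.
\end{theorem}

For $L<\beta$ there are no eigenvalues \cite{AYZ}, so that $\calT\equiv1$. The dynamical phase diagram therefore has three regions:

\begin{center}
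\begin{minipage}{.62\textwidth}
\begin{description}[itemsep=.5ex]
\item[I] $L>2\beta$: exponential decay at rate $L-2\beta$
\item[II] $\beta<L<2\beta$: power-law tails with exponent $p_*$
\item[III] $L<\beta$: no localization
\end{description}
\end{minipage}
\begin{minipage}{.25\textwidth}
\begin{tikzpicture}[scale=2.2,font=\footnotesize]
\fill[blue!20] (0,0)--(.5,1)--(0,1)--cycle;
\fill[orange!35] (0,0)--(1,1)--(.5,1)--cycle;
\fill[gray!20] (0,0)--(1,0)--(1,1)--cycle;
\draw[thick] (.5,1)--(0,0)--(1,1);
\draw[->] (0,0)--(1.1,0) node[right]{$\beta$};
\draw[->] (0,0)--(0,1.1) node[above]{$L$};
\node at (.17,.75){I}; \node at (.57,.78){II}; \node at (.7,.3){III};
\end{tikzpicture}
\end{minipage}
\end{center}

\begin{remark}
We add a few comments on these statements.
\begin{enumerate}[itemsep=1ex]
\item For $\beta=0$, Theorem \ref{thm:rate} gives $\gamma_-=\gamma_+=L$, which contains the result of \cite{JKL,GYZ}. For $0<\beta<L$ the two rates differ.
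\item The averaged mean square displacement $\calM_2$ has its own transition at $L=4\beta/3$, inside the region of almost sure Anderson localization.
\item The value $2\beta$ is Liu's spectral threshold for the phases $2\theta\in\alpha\bbZ+\bbZ$. These form a null set, but the proofs show that exponentially small neighbourhoods of them dominate the average. In region II, phases at distance about $\lambda^{-q_k/2}$ from them let the particle travel a distance about $q_{k+1}\lambda^{-q_k/2}$.
\item We do not decide whether $\calM_{p_*}$ is finite. On the line $L=\beta$, where the spectral type depends on finer properties of $\alpha$ \cite{AJZ}, the proof gives $\calM_p=\infty$ for $p>1$ and says nothing about $p\le1$.
\end{enumerate}
\end{remark}

The proofs rest on two further statements. Write
\[
[x]=2\sin\pi x,\qquad P_m=\prod_{r=1}^m[r\alpha],\qquad P_0=1.
\]
The first is an explicit bound that holds for all parameters.

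\begin{theorem}\label{thm:pointwise}
There are constants $K_N=e^{o(N)}$, depending only on $\alpha$, such that for all $\theta$ and all $n,n'$ with $N=|n-n'|\ge1$,
\[
Q_\theta(n,n')\le\frac{K_N\,\lambda^{-N}}{|P_{2N}|}\sum_{|r|\le N}\frac1{\|2\theta+(n+n'+r)\alpha\|}.
\]
\end{theorem}

The second is its dual counterpart. By an \emph{eigenfunction} we always mean a real, normalized $\ell^2$ eigenfunction. For an eigenfunction $u$ of $H_\theta$ let
\[
J(u)=\sum_nu_n^2\sin2\pi(\theta+n\alpha).
\]
Up to a constant factor this is the Wronskian of the two Bloch waves that duality attaches to $u$; see \eqref{eq:casorati}.

\begin{theorem}\label{thm:dual}
Let $u$ be an eigenfunction of $H_\theta$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=.5ex]
\item Let $N\ge0$ and $\phi_n=\pi(2\theta+(2n+N)\alpha)$. For every monic polynomial $\Pi$ of degree $N$,
\[
\sum_n\sin\phi_n\;\Pi(2\cos\phi_n)\,u_nu_{n+N}=(-\lambda)^{-N}J(u).
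\]
\item If $|u_n|\le e^{M-\sigma|n|}$ for all $n$, with $\sigma>0$ and $M\ge3$, then for some $C=C(\sigma)$,
\[
|J(u)|\ge e^{-CM\log M}\min_{|k|\le CM\log M}\|2\theta+k\alpha\|.
\]
\end{enumerate}
\end{theorem}

Part (b) is a quantitative form of the dichotomy behind \cite{Puig,CL}: the two Bloch waves can be dependent only if $2\theta\in\alpha\bbZ+\bbZ$. Bounds of this kind go back to Avila--Jitomirskaya \cite{AJ10}.

\section{Preliminaries}

We collect the required facts about time averages and sine products, and then derive the identity on which everything else depends. Constants and $o(\cdot)$ terms may depend on $\alpha$, $\lambda$ and on parameters declared fixed. They are uniform in the phase, the lattice sites and the eigenfunction.

\subsection{Time averages}

Both $A_\theta$ and $Q_\theta$ are symmetric in $n,n'$ and lower semicontinuous in $\theta$. Covariance of $H_\theta$ under translations and under reflection gives, for $X\in\{A,Q\}$,
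\begin{equation}\label{eq:cov}
X_\theta(n,n+N)=X_{\theta+n\alpha}(0,N),\qquad X_\theta(0,-N)=X_{-\theta}(0,N).
\end{equation}
Eigenvalues are simple because Wronskians are constant. Averaging $e^{itE}e^{-itH_\theta}$ over $t$, and using Wiener's theorem, we therefore get
\begin{equation}\label{eq:wiener}
|u_nu_{n'}|\le A_\theta(n,n'),\qquad
\lim_{T\to\infty}\frac1T\int_0^T|\psi_t(n)|^2dt=\sum_uu_0^2u_n^2.
\end{equation}
The inequality holds for every eigenfunction $u$, and the sum contains one eigenfunction for each eigenvalue.

\subsection{Sine products}

For a denominator $q=q_k$ we write $p=p_k$ and $\eta=|q\alpha-p|$. Recall that $1/(2q_{k+1})\le\eta\le1/q_{k+1}$ and
\begin{equation}\label{eq:cf}
\|r\alpha\|\ge\frac1{2q}\quad(0<r<q),\qquad \|r\alpha\|\ge\eta\quad(0<r<q_{k+1}).
\end{equation}
Let $0<r\le q_{k+1}/4$ and write $r=jq+i$ with $0\le i<q$. Then $j\eta\le1/(4q)$, so
\begin{equation}\label{eq:cf2}
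\|r\alpha\|=j\eta\ \text{ if }i=0,\qquad \|r\alpha\|\ge\frac1{4q}\ \text{ if }i\ne0,\qquad \|r\alpha\|\ge\frac{r\eta}q\ \text{ in both cases}.
\end{equation}
We also use $4\|x\|\le|[x]|\le2\pi\|x\|$. Define
\[
\qb mi=\frac{P_m}{P_iP_{m-i}},\qquad B_m=\max_{0\le l\le m}\ \max_{y\in\bbR}\ \prod_{r=0}^{l-1}|[y+r\alpha]|\ \ge1.
\]

\begin{lemma}\label{lem:sine}
Let $q=q_k$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=.5ex]
\item $B_m=e^{o(m)}$ and $|\qb mi|\le B_m$.
\item If $I$ consists of at most $q$ consecutive integers, then, uniformly in $y$ and $I$,
\[
\prod_{r\in I}|[y+r\alpha]|\ge e^{-o(q)}\min_{r\in I}\|y+r\alpha\|.
\]
\item If $\beta<\infty$, then $|P_M|\ge e^{-(\beta+o(1))M}$.
\item If $q/8\le M\le q_{k+1}/4$, then $|P_M|\ge e^{-o(M)}(M\eta)^{M/q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\log|[y]|$ has mean zero and is a decreasing limit of continuous functions, so unique ergodicity gives $B_m=e^{o(m)}$. By the Gauss binomial theorem, $\qb mi$ is the coefficient of $z^i$ in $\prod_{r=0}^{m-1}(1+ze^{\pi\mathrm i(2r-m+1)\alpha})$. This product has modulus at most $B_m$ on $|z|=1$.

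(b) Extend $I$ to the right to an interval $I'$ of $q$ integers, and let $r_0\in I'$ minimize $\|y+r\alpha\|$. By \cite[Lemma 9.7]{AJ09}, $\prod_{r\in I'\setminus\{r_0\}}|[y+r\alpha]|\ge q^{-C}$ with an absolute constant $C$. The set $I'\setminus(I\cup\{r_0\})$ is a union of at most two intervals, so its factors contribute at most $B_q^2$. The claim follows.

(c), (d) Split $\{1,\dots,M\}$ into an initial interval of length less than $q$, followed by $l=\lfloor M/q\rfloor$ intervals of length $q$. Apply (b) to each of them. On the initial interval $\|r\alpha\|\ge1/(2q)$.

For (c), choose $k$ with $q_k\le M<q_{k+1}$. On each full interval $\|r\alpha\|\ge\eta\ge e^{-(\beta+o(1))q}$.

For (d), the $j$-th full interval contains $jq$, and $\|r\alpha\|\ge j\eta$ on it by \eqref{eq:cf2}. Hence $|P_M|\ge e^{-o(M)}l!\,\eta^l$. Finally, $l!\ge(M/(2eq))^l$ and $M\eta\le1$.
\end{proof}

\subsection{Wronskians and divided differences}

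Let $F=(F_{n,n'})$ be a matrix commuting with $H_\theta$, for instance $g(H_\theta)$, or $F_{n,n'}=u_nu_{n'}$ for an eigenfunction $u$. Use the coordinates $s=n+n'$ and $d=n'-n$. Write $F(s,d)=F_{n,n'}$, and set $F(s,d)=0$ when $s-d$ is odd. Let $\Delta f(s)=f(s+1)-f(s-1)$. Since
\[
2\cos2\pi(\theta+n\alpha)-2\cos2\pi(\theta+n'\alpha)=[2\theta+s\alpha]\,[d\alpha],
\]
the relation $H_\theta F=FH_\theta$ reads
\begin{equation}\label{eq:wave}
\Delta_s\Delta_dF(s,d)=\lambda\,[2\theta+s\alpha]\,[d\alpha]\,F(s,d).
\end{equation}
If $F_{n,n'}=u_nu_{n'}$, then $\Delta_dF$ is the Wronskian of $u$ with a translate of $u$, and $\Delta_sF$ is its Wronskian with a mirror image of $u$. Equation \eqref{eq:wave} says by how much these fail to be constant. Comparison with a translate or a mirror image underlies the arguments of Gordon \cite{Gordon} and Jitomirskaya--Simon \cite{JS}. The Fourier transform of \eqref{eq:wave} was used by Riedel \cite{Riedel} in his study of the resolvent.

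What matters here is that both sides of \eqref{eq:wave} are products. Let
\[
D_yf(s)=\frac{f(s+1)-f(s-1)}{[y+s\alpha]}.
\]
Up to normalization, this is the Askey--Wilson divided difference operator \cite{AW}. Equation \eqref{eq:wave} says that $\lambda F=D_{2\theta}D_0F$, where $D_{2\theta}$ acts on $s$ and $D_0$ acts on $d$. The powers of $D_y$ are given by a formula of Cooper \cite{Cooper}, with coefficients
\begin{equation}\label{eq:c}
c_{m,i}(x)=(-1)^{m-i}\qb mi\frac{[x+(2i-m)\alpha]}{\prod_{r=i-m}^{i}[x+r\alpha]},\qquad 0\le i\le m.
\end{equation}
The numerator is to be cancelled against the equal factor in the denominator. After that, only factors with $|r|<m$ remain.

\begin{prop}\label{prop:key}
Let $F$ commute with $H_\theta$, let $1\le m\le d$, and assume $2\theta+(s+r)\alpha\notin\bbZ$ for $|r|<m$. Then
\begin{equation}\label{eq:key}
\lambda^mF(s,d)=\sum_{i,j=0}^mc_{m,i}(2\theta+s\alpha)\,c_{m,j}(d\alpha)\,F(s+2i-m,\,d+2j-m).
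\end{equation}
\end{prop}

\begin{proof}
The two divided differences act on different variables, so they commute and $\lambda^mF=D_{2\theta}^mD_0^mF$ at $(s,d)$. The iteration uses \eqref{eq:wave} only at points $(s+r,d+r')$ with $|r|,|r'|<m$, where no denominator vanishes.

It remains to check Cooper's formula $D_y^mf(s)=\sum_ic_{m,i}(y+s\alpha)f(s+2i-m)$. This amounts to the recursion
\[
[x]\,c_{m+1,i}(x)=c_{m,i-1}(x+\alpha)-c_{m,i}(x-\alpha),
\]
with $c_{0,0}=1$ and $c_{m,-1}=c_{m,m+1}=0$. Insert \eqref{eq:c} and remove the common factors. With $a=i\alpha$ and $b=(m+1-i)\alpha$, what is left is the trigonometric identity $[x][a+b]=[a][x-b]+[b][x+a]$.
\end{proof}

If $m=q$ and $\eta$ is small, only the two extreme coefficients matter.

\begin{lemma}\label{lem:period}
Let $q=q_k$ and $x\notin\bbZ$, and assume that $\mu=\min_{0<|r|<q}\|x+rp/q\|\ge q^2\eta$. There is a sign $\kappa$, depending only on $p$ and $q$, such that for $0\le i\le q$,
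\[
\kappa\,[qx]\,c_{q,i}(x)=\mathbf 1_{i=q}-\mathbf 1_{i=0}+O\big(e^{o(q)}\eta/\mu\big).
\]
\end{lemma}

\begin{proof}
The multiplication formula for the sine gives $\prod_{r=0}^{q-1}[x+rp/q]=\kappa[qx]$. Replacing $x$ by $-x$, we get $\prod_{r=1-q}^{0}[x+rp/q]=(-1)^{q+1}\kappa[qx]$. For $|r|<q$ we have $[x+r\alpha]=[x+rp/q](1+O(\eta/\mu))$, with no error when $r=0$. This settles $i=q$ and $i=0$.

For $0<i<q$, \eqref{eq:cf} gives
\[
\Big|\qb qi\Big|=\frac{|[q\alpha]|}{|[i\alpha]|}\,\Big|\qb{q-1}{i-1}\Big|\le\pi q\eta B_q.
\]
In \eqref{eq:c}, the $q$ factors with $i-q\le r<i$ have a product of modulus comparable to $|[qx]|$. The factor with $r=i$ has modulus at least $\mu$, and the numerator has modulus at most $2$.
\end{proof}

\section{Proofs}

We first deduce the main results from Theorems \ref{thm:pointwise} and \ref{thm:dual}. The proofs of those two theorems come last and use only Section 3. Both lower bounds come from the sets of phases
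\[
\Theta(q,\zeta)=\{\theta\in\bbT:\ \zeta\le\|2q\theta\|\le2\zeta\},
\]
which have measure $2\zeta$ for $\zeta\le1/4$.

\subsection{Proof of Theorem \ref{thm:rate}}

Since $A\le Q$, it suffices to bound $Q$ from above and $A$ from below.

\medskip\noindent\emph{Upper bounds.} Fix $0<\rho<1$. We have $Q_\theta\le Q_\theta^\rho$, and $\|y\|^{-\rho}$ is integrable. Theorem \ref{thm:pointwise} therefore gives
\[
\int_\bbT Q_\theta(0,N)\,d\theta\le C_\rho(2N+1)\Big(\frac{K_N\lambda^{-N}}{|P_{2N}|}\Big)^{\rho}.
\]
Apply Lemma \ref{lem:sine}(c) and let $\rho\to1$. This shows $\gamma_-(Q)\ge L-2\beta$, and $\gamma_-(Q)\ge0$ is trivial. If $2N\in\{q_k-1,q_k-2\}$, then $|P_{2N}|\ge e^{-o(N)}$ by Lemma \ref{lem:sine}(b) and \eqref{eq:cf}. Hence $\gamma_+(Q)\ge L$.

\medskip\noindent\emph{The bound $\gamma_+(A)\le L$ for $L>\beta$.} By \cite{AYZ}, for almost every $\theta$ the operator $H_\theta$ has an exponentially decaying eigenfunction $u$. If $2\theta\notin\alpha\bbZ+\bbZ$, then $J(u)\ne0$ by Theorem \ref{thm:dual}(b). Use Theorem \ref{thm:dual}(a) with $\Pi(2\cos\phi)=\sin((N+1)\phi)/\sin\phi$. It gives
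\[
\lambda^{-N}|J(u)|\le\sum_n|u_nu_{n+N}|.
\]
The terms with $|n|>N^2$ are negligible. By \eqref{eq:wiener}, there are therefore $c>0$, $N_0$ and a set of phases of positive measure on which $\sum_{|n|\le N^2}A_\theta(n,n+N)\ge c\lambda^{-N}$ for all $N\ge N_0$. Integrating and using \eqref{eq:cov}, we get $\gamma_+(A)\le L$. This completes the proof when $\beta=0$.

\medskip\noindent\emph{The bound $\gamma_-(A)\le\max\{L-2\beta,0\}$ for $\beta>0$.} We may assume $\gamma_-(A)>0$. Fix $0<\sigma<\gamma_-(A)$ and $0<b<\beta$. It is enough to show that $\gamma_-(A)\le L-2b$.

The function $Z(\theta)=\sum_{n}e^{\sigma|n|}A_\theta(0,n)$ is integrable. There are arbitrarily large $q=q_k$ such that $q^3\eta\le\zeta/2$, where $\zeta=e^{-bq}$. For such $q$, let $\Theta'$ be the set of $\theta\in\Theta(q,\zeta)$ with $Z(\theta)\le\|Z\|_1/\zeta$. By Markov's inequality, $|\Theta'|\ge\zeta$.

Let $\theta\in\Theta'$. Then $A_\theta(0,n)\le e^{Cq-\sigma|n|}$. Hence $\sum_{|n|\le K}|\psi_t(n)|^2\ge1/2$ for all $t$, with some $K=O(q)$. By \eqref{eq:wiener},
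\[
\tfrac12\le\sum_{|n|\le K}\sum_uu_0^2u_n^2\le(2K+1)\max_uu_0^2.
\]
Choose a maximizing $u$. By \eqref{eq:wiener} again, $|u_n|\le A_\theta(0,n)/|u_0|\le e^{C'q-\sigma|n|}$. For $|k|\le q^3$ we have $q\|2\theta+k\alpha\|\ge\|2q\theta\|-|k|\eta\ge\zeta/2$. Theorem \ref{thm:dual}(b) now yields
\[
|J(u)|\ge e^{-Cq\log q}.
\]

Let $N=q^2$, and let $a$ be the integer nearest to $2q\theta$. For $|n|\le q^3/4$, the number $q\phi_n/\pi=2q\theta+(2n+N)q\alpha$ lies within $3\zeta$ of the integer $a+(2n+N)p$. The parity of this integer does not depend on $n$. So for one choice of sign, $|2\cos q\phi_n\pm2|\le(10\zeta)^2$ for all these $n$. Apply Theorem \ref{thm:dual}(a) to the monic polynomial of degree $N$ defined by
\[
\Pi(2\cos\phi)=(2\cos q\phi\pm2)^q.
\]
Since $|\Pi|\le4^q$ on $[-2,2]$, the terms with $|n|>q^3/4$ contribute $O(e^{-cq^3})$, which is negligible. We obtain
\[
\lambda^{-N}e^{-Cq\log q}\le(10\zeta)^{2q}\sum_{|n|\le q^3}A_\theta(n,n+N)\qquad(\theta\in\Theta').
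\]
Integrate over $\Theta'$, use \eqref{eq:cov}, and note that $\zeta^{2q}=e^{-2bN}$. This gives
\[
\int_\bbT A_\theta(0,N)\,d\theta\ge e^{-(L-2b)N-Cq\log q}.
\]
Since $q\log q=o(N)$, we conclude that $\gamma_-(A)\le L-2b$. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:moments}}

We prove an upper and a lower bound separately. Note that $p_*>1$ when $L>\beta$. In this subsection $\nu$ denotes the order of a moment, while $p=p_k$ keeps its meaning from Section 3.

\begin{prop}\label{prop:upper}
Let $L>\beta$, $1\le\nu<p_*$ and $K>0$. For every large $R$ there is a set $\calB_R\subset\bbT$ with $|\calB_R|\le R^{-\nu}$ such that
\[
Q_\theta(0,N)\le R^{-K}\qquad\text{for }\theta\notin\calB_R,\quad R\le|N|\le2R.
\]
\end{prop}

\begin{proof}
The condition $\nu<p_*$ means $\nu\beta<(\nu+1)L/2$. Fix $0<\epsilon<1/16$ so small that
\begin{equation}\label{eq:eps}
\nu(\beta+\epsilon)<(\nu+1)(L/2-\epsilon),\qquad \beta+\epsilon<L(1-2\epsilon),
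\end{equation}
and then an integer $l$ with $\epsilon l\ge K(\beta+\epsilon)$. Choose $q=q_k$ with $q_k\le16R<q_{k+1}$. For large $R$, both $R$ and $1/\eta$ are at most $e^{(\beta+\epsilon)q}$. Put
\[
\xi(\theta)=\min_{|r|\le4R}\|2\theta+r\alpha\|.
\]
We shall take $\calB_R=\{\xi<\xi_0\}$ for a suitable $\xi_0$. This set always has measure $O(R\xi_0)$. Since $\xi$ is even, \eqref{eq:cov} lets us assume $N>0$.

Use \eqref{eq:key} with $s=d=N$ and $m<N$, and let $\omega=\min_{|r-N|\le m}\|r\alpha\|$. By \eqref{eq:c} and Lemma \ref{lem:sine}(a),(b), if $m+1\le l'q$ for an integer $1\le l'\le l$, then
\begin{equation}\label{eq:short}
Q_\theta(0,N)\le e^{o(q)}\lambda^{-m}(\omega\,\xi)^{-l'}.
\end{equation}

\smallskip\noindent\emph{Case 1: $R\eta\ge e^{-(L/2-\epsilon)q}$.} Lemma \ref{lem:sine}(d) gives $|P_{2N}|\ge e^{-(L-2\epsilon)N-o(N)}$. By Theorem \ref{thm:pointwise}, $Q_\theta(0,N)\le e^{-2\epsilon N+o(N)}/\xi$. Take $\xi_0=e^{-\epsilon R}$.

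\smallskip\noindent\emph{Case 2: $R\eta<e^{-(L/2-\epsilon)q}$ and $R\ge2lq$.} Take $\xi_0=e^{-(L-2\epsilon)q}/(R\eta)$, so that $\xi_0>R\eta$. On $\calB_R$ we have $\|2q\theta\|\le q\xi_0+4R\eta\le5q\xi_0$. Hence
\[
R^\nu|\calB_R|\le10q\,(R\eta)^{\nu-1}\eta^{-\nu}e^{-(L-2\epsilon)q}\le10q\,e^{(\nu(\beta+\epsilon)-(\nu+1)(L/2-\epsilon))q},
\]
which tends to zero by \eqref{eq:eps}. Let $m=lq-1$. By \eqref{eq:cf2}, $\omega\ge R\eta/(2q)$. Off $\calB_R$, estimate \eqref{eq:short} with $l'=l$ gives
\[
Q_\theta(0,N)\le e^{-2\epsilon lq+o(q)}\le R^{-K}.
\]

\smallskip\noindent\emph{Case 3: $R<2lq$.} Now $R$ is comparable to $q$, so bounds that are exponentially small in $q$ suffice. Take $\xi_0=e^{-\epsilon Lq/2}$, and use \eqref{eq:short} with $l'=1$.

If $N\ge(1-\epsilon)q$, let $m=\lfloor(1-\epsilon)q\rfloor-1$. Then $\omega\ge\eta$, and off $\calB_R$
\[
Q_\theta(0,N)\le e^{-(L(1-3\epsilon/2)-\beta-\epsilon)q+o(q)}.
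\]
This is exponentially small by \eqref{eq:eps}.

If $N<(1-\epsilon)q$, let $m=\lfloor\epsilon q\rfloor-1$. Then $0<N-m$ and $N+m<q$, so $\omega\ge1/(2q)$. Off $\calB_R$ we get $Q_\theta(0,N)\le e^{-\epsilon Lq/2+o(q)}$.
\end{proof}

For the lower bound, we show that an eigenfunction of $H_\theta$ is an approximate eigenfunction of an almost Mathieu operator with step $q$ and coupling $\lambda^q$. For $\alpha=p/q$ this would be exact, by Chambers' relation \cite{Chambers}. For the phases we choose, the new potential is nearly linear with a tiny slope, and this forces the eigenfunction to spread.

\begin{prop}\label{prop:lower}
Fix $0<\epsilon<L/4$. Let $q=q_k$ be large, put $\tau=\lambda^{-q/2}$, and assume $\eta\le e^{-3\epsilon q}\tau$. Let
\[
\zeta=e^{\epsilon q}\tau,\qquad R=e^{-2\epsilon q}\tau/\eta.
\]
If $\theta\in\Theta(q,\zeta)$, then every eigenfunction $u$ of $H_\theta$ satisfies $\sum_{|n|\ge R}u_n^2\ge1/(7q)$.
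\end{prop}

\begin{proof}
We may assume $\sum_{|n|<R}u_n^2\ge1/2$. Choose $0\le n_0<q$ such that the sites $n_j=n_0+jq$ with $|n_j|<R$ carry mass at least $1/(2q)$. Put
\[
a_j=u_{n_j},\qquad m_j=\max_{|r|\le q}|u_{n_j+r}|,\qquad w_j=2\lambda^q\cos2\pi q(\theta+n_j\alpha).
\]
Let $(Ta)_j=a_{j+1}+a_{j-1}$ and $j_1=\lfloor\tau/\eta\rfloor$. Note that $\sum_jm_j^2\le3$ and $R=o(j_1)$.

\smallskip\noindent\emph{Step 1: an approximate eigenvalue equation.} Let $-j_1\le j<j'\le j_1$, and set $s=n_j+n_{j'}$ and $d=(j'-j)q$. Since $|s|\eta=O(q\tau)=o(\zeta)$, the point $x_1=2\theta+s\alpha$ satisfies $\|qx_1\|\ge\zeta/2$. The point $x_2=d\alpha$ satisfies $0<\|x_2\|\le2\tau$. Lemma \ref{lem:period} therefore applies to $x_1$ with $\mu\ge\zeta/(2q)$, and to $x_2$ with $\mu\ge1/(2q)$.

Apply \eqref{eq:key} with $m=q$ to $F_{n,n'}=u_nu_{n'}$, and multiply by $[qx_1][qx_2]$. On the left, $\lambda^q[qx_1][qx_2]=w_j-w_{j'}$. On the right, the four corner terms give $a_j(Ta)_{j'}-(Ta)_ja_{j'}$, and every entry of $F$ that occurs has modulus at most $m_jm_{j'}$. Thus
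\[
a_j\,((T+w)a)_{j'}-((T+w)a)_j\,a_{j'}=O\big(e^{o(q)}\eta/\zeta\big)\,m_jm_{j'}.
\]
By antisymmetry this holds for all $|j|,|j'|\le j_1$. Multiply by $a_j$, sum over $|j|\le j_1$, and divide by $\sum_{|j|\le j_1}a_j^2\ge1/(2q)$. We obtain a real number $E'$ such that
\[
((T+w-E')a)_{j'}=O\big(e^{o(q)}\eta/\zeta\big)\,m_{j'},\qquad|j'|\le j_1.
\]

Let $\chi_j=\min\{1,(2-2|j|/j_1)_+\}$, and put $v=\chi a$ and $h=(T+w-E')v$. The commutator of $T$ and $\chi$ has norm at most $4/j_1$, and $e^{o(q)}/\zeta\le1/\tau$. Hence
\begin{equation}\label{eq:quasi}
\|h\|=O(\eta/\tau),\qquad\|v\|^2\ge1/(2q).
\end{equation}

\smallskip\noindent\emph{Step 2: the slope of $w$.} We have $w_j-w_{j+1}=\lambda^q[q(2\theta+s\alpha)][q^2\alpha]$ with $s=2n_0+(2j+1)q$. The parity of $s$ does not depend on $j$, and $|s|\eta=o(\zeta)$ for $|j|\le j_1+2$. So in this range
\begin{equation}\label{eq:slope}
w_{j+1}-w_j=\omega\,(1+o(1)),\qquad|\omega|\asymp\lambda^q\zeta q\eta=q\,e^{\epsilon q}\eta/\tau,
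\end{equation}
where $\omega$ does not depend on $j$. In particular,
\[
\omega=o(1),\qquad|\omega|R/q=O(e^{-\epsilon q}),\qquad\|h\|=o(|\omega|\,\|v\|).
\]

\smallskip\noindent\emph{Step 3: a virial argument.} Since $T$ is symmetric and commutes with translations,
\[
\sum_j(w_j-w_{j+i})v_jv_{j+i}=\sum_j(h_jv_{j+i}-h_{j+i}v_j),\qquad i=1,2.
\]
The right side is $o(|\omega|\,\|v\|^2)$. By \eqref{eq:slope}, $\sum_jv_jv_{j+i}=o(\|v\|^2)$ for $i=1,2$. With $E''=E'-w_0$, it follows that
\begin{align*}
\|(T-E'')v\|^2&=(2+E''^2)\|v\|^2+2\sum_jv_jv_{j+2}-4E''\sum_jv_jv_{j+1}\\
&\ge(1-o(1))(2+E''^2)\|v\|^2.
\end{align*}
We now bound the same norm from above. On the set $|n_j|<R+q$ we have $w_j-w_0=o(1)$, so $(T-E'')v=h-(w-w_0)v$ has norm $o(\|v\|)$ there. On the complement, $(T-E'')v$ involves only entries $v_j$ with $|n_j|\ge R$. Its squared norm there is at most
\[
(2+|E''|)^2\sum_{|n|\ge R}u_n^2\le3(2+E''^2)\sum_{|n|\ge R}u_n^2.
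\]
Comparing the two bounds gives $\sum_{|n|\ge R}u_n^2\ge(1-o(1))\|v\|^2/3$. The claim follows from \eqref{eq:quasi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $1\le\nu<p_*$, and apply Proposition \ref{prop:upper} with $K=\nu+1$. On $\calB_R$ we use $\|\psi_t\|=1$. This gives
\[
\int_\bbT\sup_t\sum_{R\le|n|\le2R}|\psi_t(n)|^2\,d\theta\le2R^{-\nu}
\]
for large $R$. Summing over dyadic scales, we get $\calT(R)=O(R^{-\nu})$ and $\calM_{\nu'}<\infty$ for $0<\nu'<\nu$.

Next take $\nu=1$, any integer $K$, and $R=2^i$. By the Borel--Cantelli lemma, for almost every $\theta$ the correlator $Q_\theta(0,N)$ decays faster than every power of $|N|$. This proves the last assertion of the theorem.

For the converse, let $L<2\beta$. Fix $b\in(L/2,\beta)$ and $0<\epsilon<L/4$ with $3\epsilon<b-L/2$. There are arbitrarily large $q=q_k$ with $\eta\le e^{-bq}$, and Proposition \ref{prop:lower} applies to them. For $\theta\in\Theta(q,\zeta)$, \eqref{eq:wiener} gives
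\[
\lim_{T\to\infty}\frac1T\int_0^T\sum_{|n|<R}|\psi_t(n)|^2dt=\sum_uu_0^2\sum_{|n|<R}u_n^2\le1-\frac1{7q}.
\]
Therefore $\calT(R)\ge2\zeta/(7q)\ge e^{-Lq/2}$, while $R\ge e^{(b-L/2-2\epsilon)q}$. Hence
\[
\liminf_{R\to\infty}\frac{-\log\calT(R)}{\log R}\le\frac{L}{2b-L-4\epsilon}.
\]
Let $\epsilon\to0$ and $b\to\beta$. The right side tends to $p_*$. Since $\calM_\nu\ge R^\nu\calT(R)$, the moments of order $\nu>p_*$ are infinite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pointwise}}

We may assume that $n'-n=N$ and that the right side of the inequality is finite. Apply \eqref{eq:key} to $F=g(H_\theta)$ with $m=d=N$. All entries of $F$ have modulus at most $1$, so it suffices to bound the coefficients.

For $1\le j\le N$, formula \eqref{eq:c} gives
\[
|c_{N,j}(N\alpha)|=\Big|\frac{P_N}{P_jP_{N-j}}\cdot\frac{[2j\alpha]P_{j-1}}{P_{N+j}}\Big|
=\Big|2\cos(\pi j\alpha)\qb{2N}{N+j}\frac{P_N}{P_{2N}}\Big|.
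\]
Also $|c_{N,0}(N\alpha)|=1/|P_N|=|\qb{2N}NP_N/P_{2N}|$. Thus for all $j$,
\begin{equation}\label{eq:cd}
|c_{N,j}(N\alpha)|\le2B_{2N}\,\frac{|P_N|}{|P_{2N}|}.
\end{equation}

For the other coefficients, let $z=e^{2\pi\mathrm iy}$ and $z_r=e^{-2\pi\mathrm ir\alpha}$ for $0\le r\le N$. Then $|z-z_r|=|[y+r\alpha]|$ and $\prod_{l\ne r}|z_r-z_l|=|P_rP_{N-r}|$. The partial fraction expansion of $1/\prod_r(z-z_r)$ yields
\[
\prod_{r=0}^N\frac1{|[y+r\alpha]|}\le\sum_{r=0}^N\frac1{|P_rP_{N-r}|\,|[y+r\alpha]|}\le\frac{B_N}{4|P_N|}\sum_{r=0}^N\frac1{\|y+r\alpha\|}.
\]
With $y=x+(i-N)\alpha$, formula \eqref{eq:c} gives
\begin{equation}\label{eq:cs}
|c_{N,i}(x)|\le\frac{B_N^2}{2|P_N|}\sum_{|r|\le N}\frac1{\|x+r\alpha\|}.
\end{equation}
Take $x=2\theta+(n+n')\alpha$, multiply \eqref{eq:cd} by \eqref{eq:cs}, and sum over $i$ and $j$. The factor $P_N$ cancels, and the theorem follows with $K_N=(N+1)^2B_{2N}^3$. \hfill\qedsymbol

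\subsection{Proof of Theorem \ref{thm:dual}}

(a) Let $F_{n,n'}=u_nu_{n'}$ and $\varphi_s=\pi(2\theta+s\alpha)$. Define the absolutely convergent sums
\[
I(k,d)=\sum_s\sin(k\varphi_s)F(s,d).
\]
Then $I(1,0)=J(u)$, and $I$ is odd in $k$. Multiply \eqref{eq:wave} by $\cos(k\varphi_s)$ and sum by parts in $s$. We obtain
\begin{equation}\label{eq:dualwave}
[k\alpha]\big(I(k,d+1)-I(k,d-1)\big)=\lambda\,[d\alpha]\big(I(k+1,d)-I(k-1,d)\big).
\end{equation}
This is the Aubry dual form of \eqref{eq:wave}. Taking $k=0$ gives
\begin{equation}\label{eq:cons}
I(1,d)=0\qquad(d\ne0).
\end{equation}
Induction on $k$ in \eqref{eq:dualwave} then shows that $I(k,d)=0$ whenever $0\le k\le d$. For $k=d\ge1$, the factors $[k\alpha]$ cancel, and \eqref{eq:dualwave} reduces to $-I(k,k-1)=\lambda I(k+1,k)$. Hence
\[
I(N+1,N)=(-\lambda)^{-N}J(u).
\]
Finally, $\sin\phi\;\Pi(2\cos\phi)$ equals $\sin((N+1)\phi)$ plus a linear combination of $\sin(k\phi)$ with $1\le k\le N$. This proves (a).

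\medskip
(b) Let $h=\sigma/(4\pi)$. The function $f(z)=\sum_nu_ne^{2\pi\mathrm inz}$ is holomorphic and bounded by $e^{CM}$ in the strip $|\Im z|<h$. It satisfies $|f(x_0)|\ge1$ for some $x_0\in[0,1]$. We claim that
\begin{equation}\label{eq:casorati}
e^{2\pi\mathrm i\theta}f(z+\alpha)f(-z)-e^{-2\pi\mathrm i\theta}f(z)f(-z-\alpha)=2\mathrm iJ(u).
\end{equation}
Indeed, the $d$-th Fourier coefficient of the left side is $2\mathrm ie^{\pi\mathrm id\alpha}I(1,d)$, so \eqref{eq:casorati} follows from \eqref{eq:cons}.

Map the strip conformally onto the unit disc, sending $x_0$ to $0$. The rectangle $\mathcal R=\{0\le\Re z\le1,\ |\Im z|\le h/2\}$ goes into a smaller disc whose radius depends only on $h$. By Jensen's formula, $f$ has at most $CM$ zeros $z_i$ in a slightly larger disc. Divide out their Blaschke factors and apply Harnack's inequality. This gives
\[
|f(z)|\ge e^{-CM}\prod_i|z-z_i|\qquad(z\in\mathcal R).
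\]
Choose $y\in(0,h/2)$ at distance at least $c/M$ from all the numbers $\pm\Im z_i$. By periodicity, $|f|\ge e^{-CM\log M}$ on both lines $\Im z=\pm y$.

The function $y'\mapsto\int_0^1\log|f(x+\mathrm iy')|\,dx$ is convex on $(-h,h)$. It is at most $CM$ everywhere and at least $-CM\log M$ at $y'=\pm y$. Its slopes at $\pm y$ are $-2\pi$ times the winding numbers of $f$ along the two lines, so these winding numbers are $O(M\log M)$. We can therefore write
\[
G(x):=\frac{f(x+\mathrm iy)}{f(-x-\mathrm iy)}=e^{2\pi\mathrm ikx+\psi(x)}\qquad(x\in\bbR),
\]
where $\psi$ is continuous and $1$-periodic and $|k|\le CM\log M$. Evaluate \eqref{eq:casorati} at $z=x+\mathrm iy$ and divide by its second term. This gives
\[
\Big|e^{4\pi\mathrm i\theta}\frac{G(x+\alpha)}{G(x)}-1\Big|\le\varrho:=|J(u)|\,e^{CM\log M}.
\]
If $\varrho>1/2$, there is nothing to prove. Otherwise the continuous function
\[
2\pi\mathrm i(2\theta+k\alpha)+\psi(x+\alpha)-\psi(x)
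\]
stays within $2\varrho$ of a single point of $2\pi\mathrm i\bbZ$. Integrating over $x\in[0,1]$ removes $\psi$ and gives $\|2\theta+k\alpha\|\le\varrho$. \hfill\qedsymbol

\end{document}
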